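# The character of the archimedean theta lift

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every real reductive dual pair, we prove that the algebraic and smooth theta lifts agree in every homological degree. We then give a closed formula for the character of their alternating sum, with no assumption of compactness, unitarity or relative size. The formula coincides with Przebinda's Cauchy–Harish-Chandra integral. This settles his conjecture on the transfer of characters: it is true for the alternating sum, and false in general for the big theta lift itself.

## 1. Introduction

Let $(G,G')$ be an irreducible reductive dual pair in a real symplectic group $\mathrm{Sp}(W)$, with maximal compact subgroups $K,K'$. Let $\omega$ be the smooth oscillator representation and $\mathcal P\subset\omega$ the Fock model. Let $\pi$ be a Harish-Chandra module of the metaplectic cover of $G$, with Casselman–Wallach (CW) globalization $\pi^\infty$ and character $\chi_\pi$. Put
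$$\Theta_i(\pi)=H_i(\mathfrak g,K;\mathcal P\otimes\pi),\qquad \Theta_i^\infty(\pi)=H_i(\mathfrak g,K;\omega\hat\otimes\pi^\infty),\qquad \mathrm{EP}(\pi)=\sum_i(-1)^i[\Theta_i(\pi)].$$
For irreducible $\pi$, the groups in degree zero are Howe's algebraic and smooth big theta lifts of $\pi^\vee$ [Ho].

### Previous results

*Comparison of the two lifts.* The $\Theta_i(\pi)$ have finite length [Ki], and the $\Theta_i^\infty(\pi)$ are CW representations [GX]. Bao and Sun [BS] proved that the two correspondences of irreducible representations agree for pairs that are not quaternionic of type I. For big lifts, only a surjection from $\Theta_0(\pi)$ onto the Harish-Chandra module of $\Theta_0^\infty(\pi)$ was available in general; see [GW].

*Characters.* For compact $G$, McKee, Pasquale and Przebinda [MPP] obtain the character of the lift by Weyl calculus. For $\operatorname{rank}G\le\operatorname{rank}G'$, Przebinda [P1] defined the Cauchy–Harish-Chandra integral $\mathrm{Chc}^*(\chi_\pi)$. He conjectured that, for representations occurring in the correspondence, it is the character of the big lift on the Zariski identity component of $G'$, up to a constant. Bernon and Przebinda [BP] proved that it is an invariant eigendistribution.

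The conjecture was known for compact $G$, for unitary representations in the stable range [P2], and for discrete series of unitary groups of equal rank [Me]. Adams, Prasad and Savin [APS] studied $\mathrm{EP}$ over $p$-adic fields and asked for the real analogue.

### Notation

Let $\mathbb D$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$ with an involution (type I), or $\mathbb D_0\times\mathbb D_0^{op}$ with the exchange involution (type II). Then $G=U(V)$ and $G'=U(V')$ for nondegenerate $\mathbb D$-modules $V,V'$, one Hermitian and one skew-Hermitian. Either may be zero. We write $\operatorname{Hom}$ for $\operatorname{Hom}_{\mathbb D}$. We take $W=\operatorname{Hom}(V',V)$, with action $w\mapsto gwg'^{-1}$.

We use the metaplectic extensions by the circle and omit tildes. The circle acts on $\pi$ inversely to its action on $\omega$, so $\omega\otimes\pi$ descends to $G$.

Suppose a group preserves a decomposition $W=(Y\oplus Y^*)\oplus W_1$ with $Y,Y^*$ isotropic. We then write $\omega=\mathcal S(Y)\hat\otimes\omega_1$, with the natural unitary action on $\mathcal S(Y)$. This identifies the covers defined by $W$ and $W_1$. Replacing a stable summand of $Y$ by its dual is a partial Fourier transform and does not change the identification.

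For an automorphism $m$ of a real vector space $F$, put
$$J(m|F)=|\det(1-m)|\,|\det m|^{-1/2}=J(m|F^*).$$
The character of $L^2(F)$ at $m$ is $1/J(m|F)$. For a Cartan subgroup $H$, put $D_G(h)=\det(1-h|\mathfrak g/\mathfrak h)$ and $w(G,H)=|N_G(H)/H|$. Compact groups have volume one.

Call a regular $g'\in G'$ *generic* if it preserves a decomposition
$$V'=V'_e\oplus\bigoplus_{j=1}^r(X_j\oplus X_j^*)$$
with the following properties.

- Each $X_j$ is an isotropic simple $\mathbb D[g']$-module whose eigenvalues have modulus $\rho_j$, and $\rho_1<\dots<\rho_r<1$.
- The element $e=g'|_{V'_e}$ lies in a compact Cartan subgroup of $U(V'_e)$ and has distinct eigenvalues in the standard complex representation.

Generic elements form an open set of full measure in $G'$, or in $SO(V')$ if $G'$ is even orthogonal.

For $S\subset\{1,\dots,r\}$, put $X_S=\bigoplus_{j\in S}X_j$. Call $S$ *relevant* if we can write $V=X_S\oplus V_S\oplus X_S^*$ with $X_S$ isotropic, and $G_S=U(V_S)$ has a compact Cartan subgroup $T_S$. Let $\mathfrak n_S\subset\mathfrak g$ and $\mathfrak n'_S\subset\mathfrak g'$ be the nilradicals of the stabilizers of $X_S$.

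For $t\in T_S$, put $h=(g'|_{X_S},t)\in GL(X_S)\times G_S\subset G$. By our convention on covers, $(h,g')$ determines a metaplectic operator $u$ for $\operatorname{Hom}(V'_e,V_S)$ lying over $(t,e)$. With $\mathsf d$ the degree operator of the Fock model, put
$$\Omega_q(t,e)=\operatorname{tr}(q^{\mathsf d}u),\qquad \Omega=\lim_{q\uparrow1}\Omega_q .$$
The limit exists as a distribution in $t$ (Lemma 5). Define
$$\mathcal T[\chi](g')=\sum_{S\text{ relevant}}\frac1{w(G_S,T_S)}\int_{T_S}\frac{\chi(h)\,J(h|\mathfrak n_S)\,|D_{G_S}(t)|\,\Omega(t,e)}{J(g'|\mathfrak n'_S)\,J\big(hg'|\operatorname{Hom}(X_{S^c},V_S)\big)}\,dt.\tag{1}$$
For $\chi=\chi_\pi$, the factor multiplying $\Omega$ is analytic in $t$, by (F6) below.

### New results

**Theorem A.** For every $\pi$ and every $i$, the natural map $\Theta_i(\pi)\to\Theta_i^\infty(\pi)$ is an isomorphism onto the $K'$-finite vectors.

In particular, the algebraic and smooth correspondences also agree for quaternionic pairs.

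The next two theorems use the following hypothesis, which is part of Przebinda's conjecture:

$(*)$ If $G$ is an even orthogonal group, then $[\pi]=[\pi\otimes\det]$.

**Theorem B.** For every virtual Harish-Chandra module $\pi$ satisfying $(*)$ and every generic $g'$,
$$\chi_{\mathrm{EP}(\pi)}(g')=\mathcal T[\chi_\pi](g').$$

**Theorem C.** Assume $(*)$. Then $\mathrm{Chc}^*(\chi_\pi)=\chi_{\mathrm{EP}(\pi)}$ on the generic set. If $\pi$ is irreducible and $\operatorname{rank}G\le\operatorname{rank}G'$, this holds on the whole Zariski identity component of $G'$. Moreover:

1. Przebinda's conjecture holds whenever the higher lifts vanish. In particular, in the stable range it holds without any unitarity assumption.
2. The conjecture fails for the trivial representation of $G=\mathrm{Sp}_4(\mathbb C)$ with $G'=O_6(\mathbb C)$.

We do not treat characters on the non-identity Zariski component of an even orthogonal group.

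## 2. Quoted facts

We write $C(\mathfrak h;U)$ and $C(\mathfrak g,K;U)$ for Koszul chain complexes. A *principal series* is a representation induced from any finite-dimensional representation of a minimal parabolic subgroup. Completed tensor product with a nuclear Fréchet space is exact.

**(F1)** [Wa] The functor $\pi\mapsto\pi^\infty$ is an exact equivalence, and morphisms of CW representations have closed image. Every Harish-Chandra module embeds in a principal series and is a quotient of one.

**(F2)** [GX, Theorem 1.1] Each $\Theta_i^\infty(\pi)$ is Hausdorff and is a CW representation.

**(F3)** [CS, §§7–8] Schwartz homology is computed by the relative Koszul complex. Schwartz induction, written $\operatorname{ind}$, is exact. Shapiro's lemma holds: the $G$-homology of the Schwartz densities on $G/H$ with values in $U$ is the $H$-homology of $U$. If $Z$ is a closed Nash submanifold of $Y$ with conormal bundle $\nu$, then $\mathcal S(Y)/\mathcal S(Y\setminus Z)$ has a complete descending filtration with quotients $\mathcal S(Z;S^j\nu)$.

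**(F4)** [AGS, Lemma 6.2.2] Let an abelian Lie algebra $\mathfrak v$ act on $\mathcal S(Y)$ by multiplication through a Nash map $\phi:Y\to\mathfrak v^*$ for which $0$ is a regular value. Then the homology is $\mathcal S(\phi^{-1}(0))$, in degree zero.

**(F5)** [HS, Proposition 2.24, Theorem 3.6] For a parabolic subgroup $P=LN$, the $H_i(\mathfrak n;\pi)$ are Harish-Chandra modules of $L$. If $h\in L$ is regular in $G$ and its eigenvalues on $\mathfrak n$ have modulus less than one, then
$$\sum_i(-1)^i\chi_{H_i(\mathfrak n;\pi)}(h)=\det(1-h|\mathfrak n)\,\chi_\pi(h).$$
For even orthogonal groups we use this only on $SO$.

**(F6)** (Harish-Chandra) The character of $\pi|_K$ is a distribution that equals $\chi_\pi$ on the $G$-regular elements of $K$. On a Cartan subgroup, the product of $\chi_\pi$ and the Weyl denominator extends analytically to the points where only imaginary roots are singular.

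## 3. Proof of Theorem A

We use Howe's seesaw [Ho, §3]. There is a connected Hermitian group $M\supset G$ that maps onto the centralizer of $K'$ in $\mathrm{Sp}(W)$. For $G=\mathrm{Sp}_{2n}(\mathbb R)$, $U(p,q)$ or $O^*(2n)$, it is $G\times G$, with opposite complex structures on the two factors. The other cases are:

| $G$ | $O(p,q)$ | $\mathrm{Sp}(p,q)$ | $\mathrm{Sp}_{2n}(\mathbb C)$ | $O_n(\mathbb C)$ | $GL_n(\mathbb R)$ | $GL_n(\mathbb C)$ | $GL_n(\mathbb H)$ |
|---|---|---|---|---|---|---|---|
| $M$ | $U(p,q)$ | $U(2p,2q)$ | $\mathrm{Sp}_{4n}(\mathbb R)$ | $O^*(2n)$ | $\mathrm{Sp}_{2n}(\mathbb R)$ | $U(n,n)$ | $O^*(4n)$ |

Write $\mathfrak m_{\mathbb C}=\mathfrak m^-\oplus\mathfrak k_{M,\mathbb C}\oplus\mathfrak m^+$ and $\mathfrak q=\mathfrak k_{M,\mathbb C}\oplus\mathfrak m^-$. The group $G$ is the fixed group of an involution $\iota$ of $M$ that preserves $K_M$ and interchanges $\mathfrak m^\pm$. For each $K'$-type $\sigma$, the multiplicity space $\mathcal P_\sigma$ is zero or an irreducible lowest weight module of $M$. Its CW globalization is the multiplicity space $\omega_\sigma$.

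Let $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n_{\min}$ be an Iwasawa decomposition, and put $\mathfrak b=\mathfrak a\oplus\mathfrak n_{\min}$. Then $\dim_{\mathbb R}\mathfrak b=\dim_{\mathbb C}\mathfrak m^+$. The following transversality is familiar from the theory of the crown domain [KS]. We give a direct proof.

**Lemma 1.** For every $m\in M$, we have $\mathfrak m_{\mathbb C}=\mathfrak b_{\mathbb C}\oplus\operatorname{Ad}(m)\mathfrak q$.

*Proof.* The standard representation $\mathbb V$ of $M$ is faithful on $\mathfrak m_{\mathbb C}$ and carries an invariant Hermitian form. It splits as $\mathbb V_+\oplus\mathbb V_-$, where $\mathbb V_+$ is positive and $\mathfrak q$-stable, and $\mathbb V_-$ is negative and $\iota\mathfrak q$-stable.

Let $\xi\in\mathfrak b_{\mathbb C}\cap\operatorname{Ad}(m)\mathfrak q$. Since $\iota\xi=\xi$, it preserves the positive space $m\mathbb V_+$ and the negative space $\iota(m)\mathbb V_-$. These are complementary. Let $s$ act on them by $1$ and $-1$ respectively. Then $s\xi=\xi s$, and $\operatorname{Re}(sv,v)>0$ for $v\ne0$.

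Fix a generic dominant element of $\mathfrak a$. Let $F^{\ge\lambda}$ and $F^{>\lambda}$ be the sums of its eigenspaces with eigenvalue $\ge\lambda$ and $>\lambda$. Since $F^{>\lambda}=(F^{\ge-\lambda})^\perp$, positivity gives
$$\mathbb V=sF^{\ge-\lambda}\oplus F^{>\lambda}.$$
So $\mathbb V_\lambda=F^{\ge\lambda}\cap sF^{\ge-\lambda}$ is a $\xi$-stable complement to $F^{>\lambda}$ in $F^{\ge\lambda}$. Thus $\xi$ acts on $\mathbb V_\lambda$ by a scalar $c_\lambda$, and $c_{-\lambda}=-c_\lambda$. But $s\mathbb V_\lambda=\mathbb V_{-\lambda}$, so $c_{-\lambda}=c_\lambda$. Hence $\xi=0$, and the lemma follows by counting dimensions. ∎

For a finite-dimensional $(\mathfrak q,K_M)$-module $E$, put $N(E)=U(\mathfrak m_{\mathbb C})\otimes_{U(\mathfrak q)}E$.

**Lemma 2.** For every finite-dimensional $\mathfrak b$-module $F$, the map
$$C(\mathfrak b;N(E)\otimes F)\to C(\mathfrak b;N(E)^\infty\otimes F)$$
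is a quasi-isomorphism.

*Proof.* By exactness and Lie's theorem, we may assume that $E$ is irreducible and that $F$ is a character $\psi$. By Lemma 1, $N(E)=U(\mathfrak b_{\mathbb C})\otimes E$. So the first complex has homology $E$, in degree zero. We must show that the inclusion of $E$ into the second complex is a quasi-isomorphism. By the closed range and Hahn–Banach theorems, it suffices to prove this for the continuous duals.

Realize $M/K_M$ as the bounded domain $\mathcal D\subset\mathfrak m^+$. It is semialgebraic and is the unit ball of a norm. Call a function on $\mathcal D$ *moderate* if it is $O((1-\|z\|)^{-n})$ for some $n$. By Łojasiewicz's inequality, continuous semialgebraic functions on $\mathcal D$ are moderate.

A linear form $\lambda$ on $N(E)$ corresponds to the $E^*$-valued formal series $z\mapsto\lambda(\exp(z)\,\cdot)|_E$. The forms continuous on $N(E)^\infty$ correspond exactly to the moderate holomorphic functions on $\mathcal D$. Indeed, a continuous form gives the holomorphic section $m\mapsto\lambda(m\,\cdot)|_E$, which has moderate growth. Conversely, the components of a moderate holomorphic section generate a quotient of $N(E)$ under right differentiation. They are $K_M$-finite and $Z(\mathfrak m)$-finite, so they have uniform moderate growth by Harish-Chandra's identity $f=f*\alpha$. By the Casselman–Wallach theorem, the resulting map $N(E)\to C^\infty(M)$ extends continuously to $N(E)^\infty$. Now evaluate at $1$.

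The dual complex is therefore the cochain complex of $\mathfrak b$ with values in the moderate holomorphic sections, twisted by $\psi^{-1}$. By Lemma 1, the polynomial vector fields given by a basis of $\mathfrak b_{\mathbb C}$ form a frame on all of $\mathcal D$. The dual coframe is rational without poles in $\mathcal D$, hence moderate. So our complex is the moderate de Rham complex of a flat holomorphic connection.

We trivialize this connection. Let $B_{\mathbb C},Q\subset M_{\mathbb C}$ be the connected algebraic groups with Lie algebras $\mathfrak b_{\mathbb C},\mathfrak q$. By Lemma 1 and connectedness, $\mathcal D$ lies in a single open $B_{\mathbb C}$-orbit of $M_{\mathbb C}/Q$, and the orbit map is a finite covering. Since $\mathcal D$ is simply connected, we can write
$$\exp z=b(z)q(z),\qquad b(0)=q(0)=1,$$
with holomorphic semialgebraic maps $b:\mathcal D\to B_{\mathbb C}$ and $q:\mathcal D\to Q$. A flat frame is
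$$\Phi(z)=\psi(b(z))^{-1}E^*(q(z))^{-1},$$
where $\psi$ and $E^*$ are continued analytically along $\mathcal D$.

The entries of $\Phi^{\pm1}$ are products of holomorphic semialgebraic functions and complex powers of nowhere vanishing ones. A nowhere vanishing continuous semialgebraic function on $\mathcal D$ has bounded argument, because it changes quadrant a uniformly bounded number of times along each radius. Hence $\Phi^{\pm1}$ are moderate.

Our complex is thus the ordinary de Rham complex of moderate holomorphic $E^*$-valued forms. The radial homotopy of the Poincaré lemma preserves moderate growth. So evaluation at $0$ is a quasi-isomorphism onto $E^*$, as required. ∎

*Proof of Theorem A.* Let $U$ be a Harish-Chandra module of $M$ on which $\mathfrak q$ acts locally finitely. Let $R_i(U)$ be the homology of the cone of
$$C(\mathfrak b;U\otimes F)\to C(\mathfrak b;U^\infty\otimes F).\tag{2}$$
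There is an exact sequence $0\to U_1\to N(E)\to U\to0$ with $U_1$ of the same kind. Lemma 2 gives $R_i(U)\cong R_{i-1}(U_1)$. Since $R_i=0$ for $i<0$, the map (2) is a quasi-isomorphism.

Let $\pi$ be a principal series. Since $\mathfrak g/\mathfrak k\cong\mathfrak b$, Shapiro's lemma at the level of complexes ([BW, III.2.5] and Poincaré duality) identifies
$$C(\mathfrak g,K;U\otimes\pi)\to C(\mathfrak g,K;U^\infty\hat\otimes\pi^\infty)\tag{3}$$
with the $Z_K(\mathfrak a)$-invariant part of (2). Here $F$ is the inducing representation twisted by a character. So (3) is a quasi-isomorphism.

Every $\pi$ is a quotient of a principal series, so the same dimension shift proves that (3) is a quasi-isomorphism for every $\pi$. Now take $U=\mathcal P_\sigma$ for each $K'$-type $\sigma$. ∎

## 4. Smooth Jacquet modules

Let $L$ be reductive and let $\eta\in\mathfrak l$ be fixed by $L$. Call a representation *tame* if it is a topological product $\prod_{s\in\mathbb C}U_s$ of CW representations such that:

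- $\eta-s$ is nilpotent on $U_s$;
- only finitely many $U_s$ are nonzero in each half-plane $\operatorname{Re}s\le c$.

We call $s$ the *weight*. A bounded complex $C$ of smooth nuclear Fréchet representations of moderate growth is *tame* if its homology is tame. Its class is the formal sum $[C]=\sum_{s,i}(-1)^i[H_i(C)_s]$.

**Lemma 3.** (a) If two terms of a short exact sequence of complexes are tame, so is the third, and classes are additive.

(b) Suppose $C$ has a complete descending filtration with tame quotients $C^j$, and the least real part of a weight of $C^j$ tends to $+\infty$. Then $C$ is tame and $[C]=\sum_j[C^j]$.

*Proof.* (a) A morphism of tame representations is the product of its weight components, so it has closed image. By the open mapping theorem (see [HT1, Corollary A.11]), each homology group of the third complex is a Hausdorff extension of one tame representation by another. Polynomials in $\eta$ split off its generalized eigenspaces. The map to their product is bijective by the five lemma.

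(b) In each weight, the inverse system formed by the homology of the finite quotients is eventually constant. So its $\lim^1$ vanishes, and $H_i(C)$ maps continuously and bijectively to the limit. Apply the open mapping theorem. ∎

A complex with Hausdorff homology has a finite filtration whose quotients are quasi-isomorphic to its homology groups. So we may compute the class of an iterated Koszul complex one stage at a time, provided the intermediate homology is Hausdorff.

The next statement is Casselman's comparison theorem. See [HT2] for minimal parabolic subgroups and Xiao–Yu [XY] for general ones. We include a proof, using the Bruhat filtration and the Casselman–Jacquet method, so as to have it for covering groups.

**Proposition 4.** For a parabolic subgroup $P=LN$, the group $H_i(\mathfrak n;\pi^\infty)$ is the CW globalization of $H_i(\mathfrak n;\pi)$.

*Proof.* Choose $\eta$ with positive eigenvalues on $\mathfrak n$.

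*Step 1: the homology is CW.* Let $\pi$ be a principal series induced from $F$. Stratify $G/P_{\min}$ by $P$-orbits. By (F3), the orbit with stabilizer $R=P\cap wP_{\min}w^{-1}$ contributes the pieces $\operatorname{ind}_R^P(F^w\otimes S^j\nu)$, where $\eta$ has positive weights on the conormal space $\nu$. By Shapiro's lemma, their $\mathfrak n$-homology is the principal series of $L$ induced from
$$H_i(\mathfrak r\cap\mathfrak n;F^w\otimes S^j\nu),\tag{4}$$
twisted by a character independent of $j$. By Lemma 3, $C(\mathfrak n;\pi^\infty)$ is tame.

A general $\pi$ has a right resolution by principal series. A sufficiently long finite truncation computes $H_i(\mathfrak n;\pi^\infty)$, so this group is tame too. By the Casselman–Osborne lemma, a nonzero polynomial in $\eta$ annihilates it. It is therefore CW.

*Step 2: $P$ minimal.* By dimension shifting, we may assume that $\pi$ is a principal series. Suppose the cone of $C(\mathfrak n;\pi)\to C(\mathfrak n;\pi^\infty)$ has nonzero homology, and let $s$ be a weight in it of least real part.

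Put $F_k=U(\mathfrak n)/\mathfrak n^kU(\mathfrak n)$. All composition factors of $F_k$ except its trivial quotient have positive weight. So the cone of
$$C(\mathfrak n;\pi\otimes F_k)\to C(\mathfrak n;\pi^\infty\otimes F_k)$$
has nonzero homology of weight $s$ for every $k\ge1$. We show that this is impossible.

In degree zero, the map is $\pi/\mathfrak n^k\pi\to\pi^\infty/\mathfrak n^k\pi^\infty$. It is surjective by density and Step 1. It is injective by (F1) and Frobenius reciprocity.

Let $i>0$ and let $k$ be large. The system $H_i(\mathfrak n;\pi\otimes F_k)_s$ is eventually constant in $k$. It is pro-zero by the Artin–Rees lemma, since $\pi$ is finitely generated over $U(\mathfrak n)$. So it vanishes. On the smooth side, the contributions are the groups (4) with coefficients tensored by $F_k$. In weight $s$ we may replace $F_k$ by $U(\mathfrak n)$, which is free over $U(\mathfrak r\cap\mathfrak n)$. So these vanish as well, a contradiction.

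*Step 3: general $P$.* Let $C$ be the cone of the map from $C(\mathfrak n;\pi)$ to the $(K\cap L)$-finite part of $C(\mathfrak n;\pi^\infty)$. Its homology has finite length, by (F5) and Step 1. Let $\mathfrak n_L$ be the nilradical of a minimal parabolic subalgebra of $\mathfrak l$. Step 2, applied to $G$ and to $L$, shows that $C(\mathfrak n_L;C)$ is acyclic. The lowest nonzero homology group $U$ of $C$ would then satisfy $U=\mathfrak n_LU$. This contradicts Casselman's subrepresentation theorem. ∎

## 5. Elliptic elements

**Lemma 5.** Let $T\subset G$ and $T'\subset G'$ be compact Cartan subgroups.

(a) For generic $e\in T'$, the functions $\Omega_q(\cdot,e)$ converge as distributions on $T$ when $q\uparrow1$, locally uniformly in $e$.

(b) Let $\varphi$ be a test function on the generic part of $T'$. Then $|D_G(t)|^{1/2}\int\Omega_q(t,e)\varphi(e)\,de$ is bounded uniformly in $t$ and $q$.

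*Proof.* Let $t_i$ be the eigenvalues of $t$ that serve as coordinates on $T$, and let $e_j$ be all the eigenvalues of $e$. Since $\mathcal P$ is a symmetric algebra, $\Omega_q$ is a unitary character times
$$\prod_{i,j}\big(1-q(t_i/e_j)^{\pm1}\big)^{-1},$$
with one sign for each pair $(i,j)$. If $G$ is odd orthogonal, there are further factors $(1\pm qe_j)^{-1}$. These are harmless, since then $e_j\ne\pm1$.

In each variable $t_i$, the limiting poles are simple and distinct. The function $(1-qu)^{-1}$ converges as a distribution on the circle. This proves (a).

For (b), localize so that each coordinate $e_j$ of $T'$ lies in a small arc, and the arcs are separated. Outside the unitary case, we may also separate them from their inverses and from $\pm1$. Group the factors according to the variable $e_j$.

Partial fractions reduce the integral in $e_j$ to bounded Cauchy integrals. The coefficients are $O(\prod|\lambda-\lambda'|^{-1})$, where the product runs over pairs of eigenvalues of $t$ near the $j$-th arc. If $G'$ is odd orthogonal, then $G$ is symplectic and there are further factors $O(|1-t_i^2|^{-1})$. All these factors correspond to distinct positive roots of $G$. Their product is therefore $O(|D_G(t)|^{-1/2})$. ∎

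**Proposition 6.** Theorem B holds when $r=0$, that is, when $g'=e$.

*Proof.* Let $\mathfrak p,\mathfrak p'$ be the complexified Cartan complements, placed in degree two. For a finitely generated graded $(S(\mathfrak p),K)$-module $Z$, put
$$\varepsilon(Z)=\sum_j(-1)^j\operatorname{Tor}_j^{S(\mathfrak p)}(Z,\mathbb C).$$
This virtual character of $K$ is additive and does not change under shifts of the grading. The Koszul complex gives
$$\varepsilon(Z)(k)=\lim_{q\uparrow1}\det(1-q^2k|\mathfrak p)\operatorname{tr}(q^{\deg}k\,|Z).\tag{5}$$
For a good filtration on $\pi$, it also shows that $\varepsilon(\operatorname{gr}\pi)$ is $\det(1-k|\mathfrak p)$ times the $K$-character of $\pi$. We use the same notation for $G'$.

Filter $\mathcal P$ by degree, and give $C(\mathfrak g,K;\mathcal P\otimes\pi)$ the product filtration. Take a finite equivariant free resolution $S(\mathfrak p)\otimes\tau_j$ of $\operatorname{gr}\pi$. The first page of the spectral sequence is then the homology of a complex with terms $(\operatorname{gr}\mathcal P\otimes\tau_j)^K$.

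These terms are finitely generated over $S(\mathfrak p')$. This follows from the seesaw of §3 with $G$ and $G'$ exchanged, because $\mathfrak p'$ projects isomorphically onto $\mathfrak m'^+$. Since $S(\mathfrak p')$ is noetherian, the spectral sequence stabilizes after finitely many pages. Its limit is $\operatorname{gr}\Theta_*(\pi)$. Additivity, (5) and (F6) give
$$\det(1-e|\mathfrak p')\,\chi_{\mathrm{EP}(\pi)}(e)=\lim_{q\uparrow1}\det(1-q^2e|\mathfrak p')\int_K\Omega_q(k,e)\,\varepsilon(\operatorname{gr}\pi)(k)\,dk.$$
We may cancel the determinants, since $e$ is regular elliptic.

The function $\varepsilon(\operatorname{gr}\pi)$ vanishes on the components of $K$ where $\det(1-k|\mathfrak p)$ is identically zero. In the even orthogonal case it vanishes off $SO(V)$, by $(*)$. On the remaining components, almost every $k$ is regular elliptic, and there $\varepsilon(\operatorname{gr}\pi)(k)=\det(1-k|\mathfrak p)\chi_\pi(k)$. Weyl's integration formula on $K$ now gives (1). ∎

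## 6. Proof of Theorem B

We use induction on $r$, for all dual pairs and all $\pi$ at once. The method is an archimedean form of Kudla's filtration [Ku]; see also [GX]. By additivity we may let $\pi$ be a module, imposing $(*)$ on the virtual sum only when we evaluate characters.

Let $r\ge1$. Put $X=X_1$ and $z=g'|_X$. Write $V'=X\oplus V'_0\oplus X^*$ and $g'=(z,g'_0)$. Let $P'=L'N'$ be the stabilizer of $X$, where $L'=GL(X)\times G'_0$. Let $\eta$ generate the positive scalars on $X$. We have
$$\mathfrak n'=\mathfrak n'_1\oplus\mathfrak n'_2,\qquad \mathfrak n'_1=\operatorname{Hom}(V'_0,X),\qquad \mathfrak n'_2\subset\operatorname{Hom}(X^*,X).$$

A superscript $0$ will refer to the pair $(G,G'_0)$. With $E=\operatorname{Hom}(X,V)$, the mixed model is
$$\omega=\mathcal S(E)\hat\otimes\omega^0.$$
The algebra $\mathfrak n'$ acts pointwise in $x\in E$. Up to fixed constants, $b\in\mathfrak n'_1$ acts by the Heisenberg operator of $xb\in\operatorname{Hom}(V'_0,V)$. The subalgebra $\mathfrak n'_2$ acts through the Gram form $(x\,\cdot,x\,\cdot)\in(\mathfrak n'_2)^*$.

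Consider the complex of $L'$-representations
$$C=C\big(\mathfrak n';C(\mathfrak g,K;\omega\hat\otimes\pi^\infty)\big).$$
By (F2), Theorem A and Proposition 4, it is tame with finitely many weights. By (F5), the character of $[C]$ at $g'$ is
$$\det(1-g'|\mathfrak n')\,\chi_{\mathrm{EP}(\pi)}(g').\tag{6}$$

We compute $[C]$ a second time, by stratifying $E$ by rank and applying (F3) and Lemma 3. The module $X$ has length one, or else it is a real plane on which $z$ has no real eigenvalue. So there are at most three strata.

### The stratum $x=0$

The graded pieces are $S^j(E^*)\otimes|\det{}_{E^*}|^{1/2}\otimes\omega^0$, and $N'$ acts trivially on them. By (F2), the corresponding complexes are tame, with weights $j+O(1)$.

Decompose $S^j(E^*)$ under $G\times GL(X)$ and apply the inductive hypothesis. Tensoring with finite-dimensional representations preserves $(*)$. The $j$-th piece therefore contributes
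$$\det(1-g'|\mathfrak n')\;\mathcal T^0\Big[h\mapsto\chi_\pi(h)\,|\det((h,z)|E^*)|^{1/2}\operatorname{tr}\big((h,z)|S^jE^*\big)\Big](g'_0).$$

For each $h$ occurring in $\mathcal T^0$, the eigenvalues of $(h,z)$ on $E^*$ have modulus at most $\rho_1/\rho_2<1$. Here we put $\rho_2=1$ if $r=1$. So the sum over $j$ converges absolutely, with all derivatives, on the tori in (1). The total contribution is
$$\det(1-g'|\mathfrak n')\;\mathcal T^0\Big[h\mapsto\frac{\chi_\pi(h)}{J((h,z)|E)}\Big](g'_0).\tag{7}$$

### The stratum of injective maps

On this stratum the Gram map is a submersion. By (F4), the $\mathfrak n'_2$-homology is $\mathcal S(Z)\hat\otimes\omega^0$ in degree zero, where $Z$ is the set of isotropic embeddings $X\to V$. If $Z$ is empty, the stratum contributes nothing.

Otherwise fix an embedding and write $V=X\oplus V_0\oplus X^*$. Let $P=(GL(X)\times G_0)N$ be the stabilizer of $X$ in $G$. By Witt's theorem, $Z=G/G_0N$. A superscript $00$ will refer to the pair $(G_0,G'_0)$.

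At the base point, $b\mapsto xb$ identifies $\mathfrak n'_1$ with the isotropic subspace $I=\operatorname{Hom}(V'_0,X)$ of $\operatorname{Hom}(V'_0,V)$. In the model $\omega^0=\mathcal S(I^*)\hat\otimes\omega^{00}$, it acts by multiplication by linear functions. Its homology is therefore $\omega^{00}$ in degree zero, by evaluation at $0$. The group $N$ acts trivially on this quotient.

We keep track of the modulus characters $\delta=|\det(\cdot|\mathfrak n)|$ and $\delta'=|\det(\cdot|\mathfrak n')|$. Elements of $\mathcal S(E)\hat\otimes\mathcal S(I^*)$ are half-densities, and the normal space to $Z\times\{0\}$ is $(\mathfrak n')^*$. So the $\mathfrak n'$-homology consists of $\omega^{00}$-valued half-densities on $Z$, twisted by $\delta'^{1/2}$. Rewriting half-densities on $Z$ as densities contributes $\delta^{-1/2}$.

By Shapiro's lemma, the homology contributed by this stratum is that of
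$$\delta'^{1/2}\otimes C\big(\mathfrak g_0,K_0;\ \omega^{00}\hat\otimes\,\delta^{-1/2}C(\mathfrak n;\pi^\infty)\big),\tag{8}$$
where $GL(X)\subset L'$ acts through $GL(X)\subset P$.

By Proposition 4, the homology of $\delta^{-1/2}C(\mathfrak n;\pi^\infty)$ is CW. A composition factor $\tau\boxtimes\pi_0$ of it contributes $\delta'^{1/2}\otimes(\tau\boxtimes\Theta^{00}_*(\pi_0))$. So (8) is tame, by (F2).

Under $(*)$, the coefficient of each $\tau$ in $\sum_i(-1)^i[H_i(\mathfrak n;\pi)]$ again satisfies $(*)$. Thus the inductive hypothesis applies. For each $h_0$ occurring in $\mathcal T^{00}$, the element $h=(z,h_0)$ contracts $\mathfrak n$, so (F5) applies too. The contribution is
$$\delta'(g')^{1/2}\;\mathcal T^{00}\big[h_0\mapsto J(h|\mathfrak n)\chi_\pi(h)\big](g'_0).\tag{9}$$

### The stratum of rank one, when $X$ is a plane

Let $B\subset GL(X)$ be the stabilizer of a line $\ell$. The map $x\mapsto\ker x$ fibres this stratum over $GL(X)/B$. So the $j$-th graded complex is induced from a complex of representations of $B\times G'_0$.

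The inducing complex is built from Schwartz sections of $S^j\nu\otimes\omega^0$ over $\operatorname{Hom}(X/\ell,V)\setminus\{0\}$, twisted by a fixed character. Here $\nu_x=\operatorname{Hom}(\ell,V/xX)^*$. The algebra $\mathfrak n'$ acts through its quotient $\mathfrak n''$, the nilradical of the stabilizer of $X/\ell$ in $U(\ell^\perp/\ell)$.

Filter the finite-dimensional factors $\Lambda(\ker(\mathfrak n'\to\mathfrak n''))$ and $S^j\nu$ so that the brackets and the unipotent groups act trivially on their graded pieces. Each resulting complex is the one treated above for injective maps $X/\ell\to V$, with a finite-dimensional representation of the Levi factors tensored in. It is therefore tame.

At the base point, $\eta$ acts together with the element of $\mathfrak g$ that scales $xX$. Its weights on $\nu$ are at least $1$. So the weights of the $j$-th complex have real part at least $j-O(1)$, and Lemma 3 applies.

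In each weight, the class of this stratum is induced from $B\times G'_0$. Since $z$ has no real eigenvalue, its character vanishes at $g'$.

### Conclusion

Evaluate the identity of classes at $g'$, weight by weight, and sum over the weights. We find that (6) is the sum of (7) and (9). That is,
$$\chi_{\mathrm{EP}(\pi)}(g')=\mathcal T^0\Big[\frac{\chi_\pi(h)}{J((h,z)|E)}\Big](g'_0)+\frac{\mathcal T^{00}\big[J(h|\mathfrak n)\chi_\pi(h)\big](g'_0)}{J(g'|\mathfrak n')}.\tag{10}$$
It remains to match this with (1). A subscript $0$ denotes the nilradicals for $G_0$ and $G'_0$.

Suppose $1\notin S$. Then
$$E=\operatorname{Hom}(X,V_S)\oplus\operatorname{Hom}(X,X_S\oplus X_S^*),\qquad \mathfrak n'_S=\mathfrak n'_{S,0}\oplus\operatorname{Hom}(X\oplus X^*,X_S).$$
The two final summands have the same $J$. So the first term of (10) is the part of (1) with $1\notin S$.

Suppose $S=\{1\}\sqcup R$. Then
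$$J(h|\mathfrak n)\,J(h_0|\mathfrak n_{R,0})=J(h|\mathfrak n_S)\,J\big(h|\operatorname{Hom}(X_R,X)\big).$$
The same identity holds in $G'$, with the same last factor. So the second term of (10) is the part of (1) with $1\in S$. This proves Theorem B. ∎

**Corollary 7.** For the pair $(GL_n(\mathbb D_0),GL_m(\mathbb D_0))$, the class $\mathrm{EP}(\pi)$ is zero if $n>m$. If $n\le m$, it is the class of the normalized induction of $\pi\boxtimes1$ from $GL_n\times GL_{m-n}$.

*Proof.* Here $S$ is relevant only when $V_S=0$. Such $S$ correspond to the $g'$-stable subspaces $U\subset\mathbb D_0^m$ of dimension $n$. So (1) becomes
$$\sum_U\frac{\chi_\pi(g'|_U)}{J\big(g'|\operatorname{Hom}(\mathbb D_0^m/U,U)\big)},$$
which is the induced character formula. ∎

This is the real analogue of [APS, Theorem 1.3].

## 7. Proof of Theorem C

### The Cauchy–Harish-Chandra integral

Let $\sigma(u)$ be the Weyl symbol of $\omega(u)$, normalized so that its integral over $W$ is the trace. For a Cartan subgroup $H\subset G$ with split part $A$, Przebinda [P1, §2] defines
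$$\mathrm{Chc}_h(g')=\frac1{\operatorname{vol}(H/A)}\int_{A\backslash W}\sigma(hg')(w)\,dw,$$
$$\mathrm{Chc}^*(\chi)=\sum_H\frac1{w(G,H)}\int_H\chi(h)\,|D_G(h)|\,\mathrm{Chc}_h\,dh.$$
The sum runs over conjugacy classes of Cartan subgroups. The integral over $A\backslash W$ is a distribution on the centralizer of $A$, pulled back by $g'\mapsto hg'$. Przebinda uses the symplectic Fourier transform of $\sigma$ and compensates by a factor involving the central element $-1$. The two forms of the definition are equivalent.

Since $\mathrm{Chc}_h$ is invariant under conjugation, we may compute it on the generic part of a Cartan subgroup of $G'$. We may also take $h$ generic. Write $h=(z_1,\dots,z_k,t)$, where $z_j$ acts on a simple block $Y_j$ with eigenvalues of modulus less than one, and $t$ is elliptic on the remaining space $V_t$. Then $H=\prod_j\mathbb F_j^\times\times T$, where each $\mathbb F_j$ is $\mathbb R$ or $\mathbb C$. We have
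$$W=\bigoplus_j(E_j\oplus E_j^*)\oplus\operatorname{Hom}(V',V_t),\qquad E_j=\operatorname{Hom}(Y_j,V').$$
The pair $(h,g')$ acts on $E_j$ by $m_jx=g'xz_j^{-1}$.

Integrating a Weyl symbol over $E_j^*$ restricts the Schwartz kernel to the diagonal. So $\mathrm{Chc}_h(g')$ is the product of the oscillator character of $\operatorname{Hom}(V',V_t)$ and the factors
$$|\det m_j|^{1/2}\int_{\mathbb F_j^\times\backslash(E_j\setminus0)}\delta_0(m_jx-x)\,dx.\tag{11}$$

The factor (11) is supported where $(Y_j,z_j)$ is isomorphic to one of the blocks $(X_i,g'|_{X_i})$. Near such a point, $E_j=\mathbb F_j\oplus E_j'$. Here $m_j$ acts on the line $\mathbb F_j$ by the ratio of the two eigenvalues, and $1-m_j$ is invertible on $E'_j$. Hence (11) is $J(m_j|E'_j)^{-1}$ times the Dirac mass at $z_j=g'|_{X_i}$, relative to the chosen Haar measure on $\mathbb F_j^\times$.

The measure $\sum_Hw(G,H)^{-1}dh$ on generic conjugacy classes is locally Haar measure on $H$. Integrating out the Dirac masses therefore leaves one term for each relevant $S$, with $V_t=V_S$ and with the measure $w(G_S,T_S)^{-1}dt$.

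The oscillator character is the boundary value of the trace on the oscillator semigroup; compare [BP, §2]. On $\operatorname{Hom}(V',V_S)$ it is therefore
$$\frac{\Omega(t,e)}{J(\operatorname{Hom}(X_S,V_S))\,J(\operatorname{Hom}(X_{S^c},V_S))}.$$
Here and below, we omit the group element from $J$.

Write $V'=X_S\oplus V'_S\oplus X_S^*$. Let $d$ be the absolute Weyl discriminant of $g'|_{X_S}$ in $GL(X_S)$. Then
$$\prod_jJ(E'_j)=d\,J(\operatorname{Hom}(X_S,V'_S))\,J(\operatorname{Hom}(X_S,X_S^*)),\qquad |D_G(h)|=d\,J(\mathfrak n_S)^2\,|D_{G_S}(t)|.$$
Splitting $\operatorname{Hom}(X_S^*,X_S)$ into its Hermitian and skew-Hermitian parts gives
$$\mathfrak n_S\oplus\mathfrak n'_S\cong\operatorname{Hom}(V_S,X_S)\oplus\operatorname{Hom}(V'_S,X_S)\oplus\operatorname{Hom}(X_S^*,X_S).$$
Multiplying the factors, we obtain exactly the integrand of (1).

It remains to justify the order of integration. Pair with a test function supported in the generic set. Then the $z_j$ stay in a compact set, on which $|D_G|^{1/2}\chi_\pi$ is bounded. By Lemma 5(b), the integral over $h$ converges absolutely and commutes with the limit $q\uparrow1$. For $q<1$ we may integrate over $t$ first, and Lemma 5(a) identifies the limit with $\mathcal T[\chi_\pi]$.

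Theorem B now gives $\mathrm{Chc}^*(\chi_\pi)=\chi_{\mathrm{EP}(\pi)}$ on the generic set.

If $\pi$ is irreducible and $\operatorname{rank}G\le\operatorname{rank}G'$, then $\mathrm{Chc}^*(\chi_\pi)$ is an invariant eigendistribution on the Zariski identity component of $G'$ [BP, Theorem 4]. By Harish-Chandra's regularity theorem, it is a locally integrable function. So the equality holds on that whole component.

### Proof of (1)

If the higher lifts vanish, then $\mathrm{EP}(\pi)=[\Theta_0(\pi)]$. By Theorem A, this is also the class of the smooth big lift.

In the stable range, the pair is of type I and the Witt index of $V'$ is at least $\dim V$. Then $\mathcal P$ is the tensor product of its $K'$-invariants and its $K'$-harmonics [HTW, §3]. So each $\mathcal P_\sigma$ is a module $N(E)\cong U(\mathfrak g)\otimes_{U(\mathfrak k)}E$. This is a projective $(\mathfrak g,K)$-module, so $\Theta_i(\pi)=0$ for all $i>0$ and all $\pi$.

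### Proof of (2)

Let $G=\mathrm{Sp}_4(\mathbb C)$ and $G'=O_6(\mathbb C)$, and let $\pi$ be trivial. In the model $\omega=\mathcal S(V^3)$, evaluation at $0$ is $G$-invariant. So $\pi$ occurs in the correspondence.

Let $g'$ be generic, with eigenvalues $z_1^{\pm1},z_2^{\pm1},z_3^{\pm1}$. The relevant sets $S$ are those with two elements, and (1) gives
$$\mathrm{Chc}^*(1)(g')=\sum_{k=1}^3\ \prod_{i\ne k}\frac{|z_i-z_i^{-1}|^2}{|z_i+z_i^{-1}-z_k-z_k^{-1}|^2}.$$
All three terms are positive. Along a generic curve $g'=\exp(sx)$, the sum is therefore asymptotic to $cs^{-4}$ as $s\downarrow0$, with $c>0$.

Now take any nonzero representation of $SO_6(\mathbb C)$ of finite length. The leading term of its character at the identity is the Fourier transform of a positive combination of nilpotent orbital measures [BV, SV]. It is homogeneous of degree $-n$, where $n$ is the complex dimension of a nilpotent orbit. For $\mathfrak{so}_6\cong\mathfrak{sl}_4$, these dimensions are $0,6,8,10,12$.

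Since $4$ is not among them, $\mathrm{Chc}^*(1)$ is not a multiple of the character of any representation of finite length. In particular, it is not a multiple of the character of the big theta lift. ∎

## References

[AGS] A. Aizenbud, D. Gourevitch, S. Sahi, *Twisted homology for the mirabolic nilradical*, Israel J. Math. 206 (2015).

[APS] J. Adams, D. Prasad, G. Savin, *Euler–Poincaré characteristic for the oscillator representation*, Progr. Math. 323 (2017).

[BP] F. Bernon, T. Przebinda, *The Cauchy Harish-Chandra integral and the invariant eigendistributions*, Int. Math. Res. Not. (2014).

[BS] Y. Bao, B. Sun, *Coincidence of algebraic and smooth theta correspondences*, Represent. Theory 21 (2017).

[BV] D. Barbasch, D. Vogan, *The local structure of characters*, J. Funct. Anal. 37 (1980).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

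[CS] Y. Chen, B. Sun, *Schwartz homologies of representations of almost linear Nash groups*, J. Funct. Anal. 280 (2021).

[GW] Z. Geng, K. Wu, *Multiplicity one property for archimedean theta correspondence*, arXiv:2609.26630.

[GX] Z. Geng, H. Xue, *Casselman–Wallach property for homological theta lifting*, arXiv:2601.14832.

[Ho] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).

[HS] H. Hecht, W. Schmid, *Characters, asymptotics and $\mathfrak n$-homology of Harish-Chandra modules*, Acta Math. 151 (1983).

[HT1] H. Hecht, J. Taylor, *Analytic localization of group representations*, Adv. Math. 79 (1990).

[HT2] H. Hecht, J. Taylor, *A remark on Casselman's comparison theorem*, Progr. Math. 158 (1998).

[HTW] R. Howe, E.-C. Tan, J. Willenbring, *Stable branching rules for classical symmetric pairs*, Trans. Amer. Math. Soc. 357 (2005).

[Ki] M. Kitagawa, *Family of $\mathscr D$-modules and representations with a boundedness property*, arXiv:2109.05556.

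[KS] B. Krötz, R. Stanton, *Holomorphic extensions of representations II*, Geom. Funct. Anal. 15 (2005).

[Ku] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).

[Me] A. Merino, *Transfer of characters for discrete series representations of the unitary groups in the equal rank case via the Cauchy–Harish-Chandra integral*, arXiv:2101.02063.

[MPP] M. McKee, A. Pasquale, T. Przebinda, *Weyl calculus and dual pairs*, arXiv preprint, 2014.

[P1] T. Przebinda, *A Cauchy Harish-Chandra integral, for a real reductive dual pair*, Invent. Math. 141 (2000).

[P2] T. Przebinda, *The character and the wave front set correspondence in the stable range*, J. Funct. Anal. 274 (2018).

[SV] W. Schmid, K. Vilonen, *Characteristic cycles and wave front cycles of representations of reductive Lie groups*, Ann. of Math. 151 (2000).

[Wa] N. Wallach, *Real reductive groups I, II*, Academic Press, 1988, 1992.

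[XY] J. Xiao, J. Yu, *A proof of Casselman's comparison conjecture*, arXiv:2611.25367.
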